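\documentclass[a4paper]{amsart}
\usepackage[british]{babel}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Aff}{\mathbb{A}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Mer}{\mathcal{K}}
\newcommand{\an}{\mathrm{an}}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\title[Approximating sections over $p$-adic curves]{Approximating sections of
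rationally connected fibrations over $p$-adic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $B$ be a smooth projective curve over a $p$-adic field $k$, and let
$\X \to B$ be a rationally connected fibration which is smooth above $B(k)$.
We prove that a continuous section over $B(k)$ is a uniform limit of algebraic
sections if and only if it is R-equivalent, point by point, to some algebraic
section.  For locally analytic sections we allow singular fibres, prescribe
finitely many jets, and obtain an error which decays exponentially with the
degree.  This answers, for all rationally connected varieties, a $p$-adic form
of the approximation question of Benoist and Wittenberg.  It extends Koll\'ar's
interpolation theorem from finite sets to the whole of $B(k)$.
\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be a local field, $B$ a smooth projective curve over $k$, and $X$ a
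smooth projective variety over $k$.  Which continuous maps $B(k) \to X(k)$ are
uniform limits of morphisms $B \to X$?  When $X = \P^1$, all of them are.  Over
$\R$ this is a form of the theorem of Weierstrass, and over a $p$-adic field it
follows from the theorem of Dieudonn\'e and Kaplansky~\cite{Kaplansky}.  The
natural class of targets in which to look for a generalisation is that of
rationally connected varieties.  One may also replace maps to $X$ by sections of
a fibration $\X \to B$.

Over the real and complex numbers the question has been much studied.  Bochnak
and Kucharz~\cite{BK} treated rational real varieties.  Benoist and
Wittenberg~\cite[Question~1.1]{BW} posed the question for all rationally
connected real varieties.  They introduced the stronger notion of \emph{tight
approximation}, in which an analytic section is approximated together with its
derivatives while finitely many jets are kept fixed.  They established it for
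homogeneous spaces of connected linear groups, and later for rationally simply
connected varieties over complex curves~\cite{BW2}.  Du, Guo and Xie~\cite{DGX}
have recently proved it for maps to any rationally connected complex variety,
together with a version for fibrations; see also the earlier work of
Gournay~\cite{Gournay}.

Much less is known about rationally connected varieties over $p$-adic curves;
see~\cite[\S 4]{Wittenberg} for a discussion.  For our question, the first
difference is that $X(k)$ is totally disconnected, so that one cannot reach one
map from another by a succession of small deformations.  The part of the
connected components is played by the classes for Manin's R-equivalence, which
are open and finite in number by a theorem of Koll\'ar~\cite{Kollar99}.  The
closest general result known to us is also due to Koll\'ar~\cite{Kollar04}: any
finite subset of one class lies on a rational curve.  This controls neither
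derivatives, nor maps which meet several classes, nor sections of non-constant
fibrations.

In this article we show that R-equivalence is the only obstruction to moving an
algebraic section.  If the fibres above $B(k)$ are smooth, then a continuous
section is a limit of algebraic ones exactly when some algebraic section lies in
the same R-equivalence class at every point; this is Corollary~\ref{cor:cont}.
It follows from Theorem~\ref{thm:main}, a necessary and sufficient condition for
tight approximation which allows singular fibres and bounds the degree.  No
hypothesis is made on $p$, on the reduction of the fibres, or on their
unirationality.  The main tool is Theorem~\ref{thm:glue}, which glues two
analytic sections that are joined by a rational curve over an annulus.  We apply
it on annuli which contain no rational points, so that the passage from one
section to the other is invisible on $B(k)$.

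\subsection{Background}

We recall the facts about rational curves that will be needed.  A general
reference is~\cite{Kollar96}.

Let $X$ be a smooth projective variety over a field $F$ of characteristic zero.
We call $X$ \emph{rationally connected} if it is so over an algebraic closure of
$F$.  \emph{R-equivalence} is the equivalence relation on $X(F)$ generated by
the pairs $(g(0),g(\infty))$, where $g \colon \P^1_F \to X$ is a morphism.  Such
a morphism is \emph{very free} if $g^* T_X$ is ample.  The field $F$ is
\emph{large} if every smooth curve with an $F$-point has infinitely many.  Every
complete discretely valued field is large.

\begin{theorem}[{Koll\'ar \cite[Theorem~23]{Kollar04}}] \label{thm:kollar}
Let $X$ be a smooth projective rationally connected variety of positive
dimension over a large field $F$ of characteristic zero.  Any finite set of
mutually R-equivalent points of $X(F)$ is contained in $g(\P^1(F))$ for some
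very free morphism $g \colon \P^1_F \to X$.
\end{theorem}

Composing $g$ with a finite map $\P^1 \to \P^1$ keeps it very free.  So two
points $x,y \in X(F)$, equal or not, are R-equivalent if and only if there is a
very free $g$ with $g(0)=x$ and $g(\infty)=y$.

If $Y \to Z$ is a smooth projective morphism of varieties, then the very free
maps from $\P^1$ to its fibres are parametrised by a disjoint union $M$ of
quasi-projective $Z$-schemes.  The morphism
\begin{equation} \label{eq:ev}
\ev = (\ev_0,\ev_\infty) \colon M \to Y \times_Z Y, \qquad
g \mapsto (g(0),g(\infty))
\end{equation}
is smooth, because $H^1(\P^1, g^*T_{Y/Z}(-2))=0$; see~\cite[II.3.5]{Kollar96}.
In particular $M$ is smooth over $Z$.

\subsection{Notation}

From now on $k/\Q_p$ is a finite extension, with absolute value normalised by
$|p|=1/p$ and extended to an algebraic closure $\bar{k}$.  The curve $B$ is
smooth, projective and geometrically integral.  Its function field is $K$, and
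$K_b$ is the completion of $K$ at a closed point $b$.

We fix a smooth projective integral variety $\X$ and a surjective morphism
$f \colon \X \to B$ whose generic fibre $X$ is rationally connected of dimension
$n \ge 1$.  Let $B^\circ \subseteq B$ be the open set above which $f$ is smooth.
The fibres $\X_b$ above $B^\circ$ are rationally
connected~\cite[IV.3.11]{Kollar96}.  We write $M$ for the scheme
in~\eqref{eq:ev} attached to $f^{-1}(B^\circ) \to B^\circ$.  Since $\X$ is smooth
over $k$, every algebraic or analytic section of $f$ lands in the locus where
$f$ is smooth.  The relative tangent bundle on that locus is denoted by $\T$.

We also fix projective embeddings of $B$ and of $\X$.  On $\bar{k}$-points they
give the ultrametric distance
\[
\dist(x,y) = \frac{\max_{i,j} |x_i y_j - x_j y_i|}{\max_i |x_i| \, \max_j |y_j|}.
\]
Let $H$ be the restriction of $\O(1)$ to $\X$.  The \emph{degree} of an
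algebraic section $s \colon B \to \X$ is $\deg s^*H$.

\subsection{Discs and analytic sections} \label{sec:discs}

We use rigid analytic geometry as in~\cite{FvdP}.  All radii belong to
$|\bar{k}^\times|$.  If $U \subset B^\an$ is an affinoid subdomain, then $\O(U)$
is a Banach algebra for the supremum norm, and there is a natural morphism
$\Spec \O(U) \to B$.  For a $B$-scheme $Y$ we write $Y(U)$ for the set of
$B$-morphisms $\Spec \O(U) \to Y$.  Since $\X$ is projective, $\X(U)$ is the set
of analytic sections of $f$ over $U$.  By rigid GAGA, an analytic section over
the whole of $B^\an$ is algebraic.

Let $b \in B(\bar{k})$.  Choose a standard affine chart in which the coordinates
$b_i$ of $b$ are integral.  Let $x_i$ be a coordinate in which a tangent vector
to $B$ at $b$ has largest absolute value, and put $z = x_i - b_i$.  By the
inverse function theorem, for small $r$ the function $z$ identifies the ball
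$\{ \dist(\,\cdot\,,b) \le r \}$ in $B_{k(b)}^\an$ with the closed disc of radius
$r$ over $k(b)$, and $|z| = \dist(\,\cdot\,,b)$ on it.  If $r$ is also smaller
than the distances between the conjugates of $b$, then this ball maps
isomorphically onto an affinoid subdomain $D(b,r) \subset B^\an$.  We call it a
\emph{disc with coordinate $z$}.  Its $\bar{k}$-points are those within distance
$r$ of a conjugate of $b$, so any two discs are nested or disjoint.

We shall use two standard facts.  The ring of functions on a closed disc, a
closed annulus or a circle $\{|z|=r\}$ is a principal ideal domain.  The
complement in $B^\an$ of a non-empty finite family of open discs
$\{|z_i|<r_i\}$, whose closed discs are disjoint, is affinoid; see~\cite{FM}.

\section{Gluing across an annulus}

Let $D(b_i,r_i'')$ be a non-empty finite family of disjoint discs with
coordinates $z_i$, and choose radii $r_i' < r_i''$.  They divide $B^\an$ into
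three affinoids
\[
\Omega = \coprod_i \{ |z_i| \le r_i' \}, \quad
A = \coprod_i \{ r_i' \le |z_i| \le r_i'' \}, \quad
V = B^\an \setminus \coprod_i \{ |z_i| < r_i'' \},
\]
which form an admissible covering.  The intersections $C' = \Omega \cap A$ and
$C'' = A \cap V$ are unions of circles, and $\Omega \cap V$ is empty.  Both
$\Omega \cup A$ and $A \cup V$ are affinoid.  We suppose given a function
$\theta \in \O(\Omega \cup A)$, equal on each disc to a constant times a
positive power of $z_i$, such that
\begin{equation} \label{eq:theta}
|\theta| = p^{-1/2} \text{ on } C', \qquad |\theta| = p^{1/2} \text{ on } C''.
\end{equation}

\begin{theorem} \label{thm:glue}
Let $\varphi \in \X(\Omega \cup A)$ and $\sigma \in \X(A \cup V)$, and suppose
that there is $g \in M(A)$ with $g(0) = \varphi$ and $g(\infty)=\sigma$ on $A$.
Let $h \in \O(\Omega \cup A)$ be a function with no zero on $A$.  Then there is
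a constant $c$ such that, for every sufficiently large integer $N$, there is an
algebraic section $s_N$ of $f$ with the following properties:
\begin{enumerate}
\item \label{g:jet} $s_N$ and $\varphi$ agree on $\Spec \O(\Omega)/(h)$;
\item \label{g:dist} $\dist(s_N,\varphi) \le c\,p^{-N/2}$ on $\Omega$;
\item \label{g:deg} $s_N$ has degree at most $cN$.
\end{enumerate}
\end{theorem}

The section $g(\theta^N)$ over $A$ is close to $\varphi$ on $C'$ and close to
$\sigma$ on $C''$.  We will perturb $\varphi$, $g$ and $\sigma$ so that the three
pieces match exactly.  The two ends of a very free curve move independently.
The linearised problem therefore splits into one problem on $\Omega \cup A$ and
another on $A \cup V$, and neither is obstructed because these spaces are
affinoid.

\begin{remark}
Perturbing maps in families with surjective differential, and gluing by an
implicit function theorem, is the method of sprays from complex Oka
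theory~\cite{Gromov,Forstneric}.  Over $p$-adic curves, the analogous step for
rational linear algebraic groups is the factorisation theorem of Harbater,
Hartmann and Krashen~\cite{HHK}.  For tori, the connection between such patching
and R-equivalence appears in~\cite{CHHKPS}.
\end{remark}

We prepare the proof with two lemmas.  Let $R = \O(U)$ for an affinoid
$U \subset B^\an$, and let $t=(t_1,\dotsc,t_l)$ be variables.  We write $R\{t\}$
for the ring of power series over $R$ which converge on some polydisc about the
origin.  Elements of the ideal $(t)$ have arbitrarily small norm on small enough
polydiscs.  Hence $1+(t)$ consists of units.  Likewise, by Newton's method, a
monic polynomial congruent to $y^j(y-1)$ modulo $(t)$ has a root in $1+(t)$.
These two properties say that $(R\{t\},(t))$ is a henselian pair.

A point of a finitely presented $R$-scheme with values in $R\{t\}$ is defined
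over some polydisc.  It can therefore be evaluated at every sufficiently small
vector $t \in R^l$.

\begin{lemma} \label{lem:spray}
Let $Y$ be a quasi-projective $R$-scheme which is smooth along $y \in Y(R)$.
\begin{enumerate}
\item \label{s:aff} Every open neighbourhood of $y$ contains an affine open
neighbourhood of $y$.
\item \label{s:spray} For some $l$ there is $e \in Y(R\{t_1,\dotsc,t_l\})$ such
that $e(0)=y$ and the differential $de \colon R^l \to y^*T_{Y/R}$ at $0$ is
surjective.
\item \label{s:coord} Suppose that $y^*T_{Y/R}$ is free of rank $n$.  Then $y$
has an affine neighbourhood $Y'$ with an \'etale morphism
$x \colon Y' \to \Aff^n_R$ such that $x(y)=0$.  Moreover, $x$ is injective on the
points of $Y'(R)$ whose affine coordinates are sufficiently close to those of
$y$.
\end{enumerate}
\end{lemma}

\begin{proof}
Embed $Y$ in $\P^a_R$.  The point $y$ corresponds to a direct summand of rank
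one in $R^{a+1}$; choose a complement to it.  The lines transverse to this
complement form an affine open subscheme $W \subset \P^a_R$ containing $y$.  In
the closure of $Y \cap W$ in $W$, which is affine, the section $y$ and the
complement of the given neighbourhood are disjoint closed sets.  Some function
equals $1$ on the first and $0$ on the second.  Inverting it
gives~(\ref{s:aff}).

We may now assume that $Y$ is smooth and affine.  A surjection
$R^l \to y^*T_{Y/R}$ defines a point of $Y$ over $R[t]/(t)^2 = R\{t\}/(t)^2$.
Points of a smooth affine scheme lift over a henselian pair~\cite{Elkik}.
Applied to $(R\{t\},(t)^2)$, this gives~(\ref{s:spray}).

For~(\ref{s:coord}), let $I$ be the ideal of $y$ and lift a basis of $I/I^2$ to
elements $x_1,\dotsc,x_n \in I$.  The resulting morphism $x$ is \'etale along
$y$, hence on an affine neighbourhood $Y'$.  The diagonal is open and closed in
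the affine scheme $Y' \times_{\Aff^n} Y'$, so it is the locus where some
idempotent $\iota$ equals $1$.  If $y_1,y_2 \in Y'(R)$ are close to $y$ and
$x(y_1)=x(y_2)$, then $\iota(y_1,y_2)$ is an idempotent of $R$ close to
$\iota(y,y)=1$.  It is therefore equal to $1$, and so $y_1=y_2$.
\end{proof}

\begin{lemma} \label{lem:ift}
Let $E,E',F$ be Banach spaces over $k$, and let $\Lambda \colon E \to F$ be a
continuous linear surjection.  Let $\Psi(w,\eta) = \Lambda w + Q(w,\eta)$ be a
map to $F$ defined near the origin of $E \times E'$.  Suppose that, for some
$c_1 \ge 1$,
\begin{gather*}
\|Q(0,\eta)\| \le c_1 \|\eta\|, \\
\|Q(w,\eta)-Q(w',\eta)\| \le c_1 \max(\|w\|,\|w'\|,\|\eta\|)\, \|w-w'\|.
\end{gather*}
Then there is a constant $c_2$ such that, for every sufficiently small $\eta$,
the equation $\Psi(w,\eta)=0$ has a solution with $\|w\| \le c_2\|\eta\|$.
\end{lemma}

\begin{proof}
By the open mapping theorem there is $c_0 \ge 1$ such that each $y \in F$ has a
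preimage under $\Lambda$ of norm at most $c_0\|y\|$.  Put $c_2=c_0c_1$, and take
$\eta$ so small that $c_2^2\|\eta\| \le 1/2$ and $\Psi(w,\eta)$ is defined for
$\|w\| \le c_2\|\eta\|$.  Starting from $w_0=0$, let $\xi_j$ be such a preimage
of $\Psi(w_j,\eta)$ and set $w_{j+1}=w_j-\xi_j$.  Then
\[
\Psi(w_{j+1},\eta) = Q(w_{j+1},\eta)-Q(w_j,\eta).
\]
By induction and the ultrametric inequality, $\|w_j\| \le c_2\|\eta\|$ and
$\|\Psi(w_j,\eta)\| \le 2^{-j}c_1\|\eta\|$ for all $j$.  So the $w_j$ converge
to a solution.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:glue}, parts~(\ref{g:jet})
and~(\ref{g:dist})]
Apply Lemma~\ref{lem:spray}(\ref{s:spray}) to $\varphi$ over $\Omega$, to $g$
over $A$, and to $\sigma$ over $V$.  We obtain points
\[
e_\Omega \in \X(\O(\Omega)\{u\}), \qquad G \in M(\O(A)\{t\}), \qquad
e_V \in \X(\O(V)\{v\})
\]
with surjective differentials.  By adding unused variables we may assume that
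$u$, $t$ and $v$ each have $l$ components.  Write $G(t;\tau)$ for the value of
the rational curve $G(t)$ at $\tau \in \P^1$.  Let
\[
E = \O(\Omega)^l \oplus \O(A)^l \oplus \O(V)^l.
\]
For small $w=(u,t,v) \in E$ and any $N$, we have three analytic sections
\begin{equation} \label{eq:pieces}
e_\Omega(hu) \in \X(\Omega), \qquad G(t;\theta^N) \in \X(A), \qquad
e_V(v) \in \X(V).
\end{equation}

Vector bundles of constant rank on $C'$ and $C''$ are trivial.  So
Lemma~\ref{lem:spray}(\ref{s:coord}) provides \'etale coordinates $x'$ on an
affine neighbourhood $Y'$ of $\varphi|_{C'}$ in $\X \times_B \Spec \O(C')$.  In
the same way we obtain $x''$ on a neighbourhood $Y''$ of $\sigma|_{C''}$.
Introduce two further variables $\tau',\tau''$, and put
\begin{align*}
\Psi' &= x'(e_\Omega(hu)) - x'(G(t;\tau')), \\
\Psi'' &= x''(e_V(v)) - x''(G(t;1/\tau'')).
\end{align*}
The four points appearing here reduce to $\varphi$ or $\sigma$ when all the
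variables are set to zero.  Since the variables lie in the Jacobson radical,
these points do lie in $Y'$ or $Y''$.  Thus $\Psi'$ and $\Psi''$ are $n$-tuples
of convergent power series without constant term, with coefficients in $\O(C')$
and $\O(C'')$ respectively.

Substitute into them the restrictions of $w \in E$, and an element
$\eta = (\tau',\tau'')$ of $E' = \O(C') \oplus \O(C'')$.  Near the origin of
$E \times E'$ we get a map $\Psi=(\Psi',\Psi'')$ to
\[
F = \O(C')^n \oplus \O(C'')^n \cong
\Gamma(C',\varphi^*\T) \oplus \Gamma(C'',\sigma^*\T),
\]
the identification being given by $dx'$ and $dx''$.  The terms of $\Psi$ which
are linear in $w$ and independent of $\eta$ are
\[
\Lambda(u,t,v) = \big( h\, de_\Omega(u) - d\ev_0(dG(t)),\;
de_V(v) - d\ev_\infty(dG(t)) \big).
\]
Every other term is either linear in $\eta$ alone or of total degree at least
two.  So $Q = \Psi - \Lambda$ satisfies the estimates of Lemma~\ref{lem:ift}.

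We claim that $\Lambda$ is surjective.  The morphism~\eqref{eq:ev} is smooth, so
the map
\[
d\ev \circ dG \colon \O(A)^l \to \Gamma(A,\varphi^*\T) \oplus \Gamma(A,\sigma^*\T)
\]
is surjective.  The image of $\Lambda$ is therefore
\[
\big( h\,\Gamma(\Omega,\varphi^*\T) + \Gamma(A,\varphi^*\T) \big) \oplus
\big( \Gamma(V,\sigma^*\T) + \Gamma(A,\sigma^*\T) \big).
\]
Tate's acyclicity theorem on the affinoid $A \cup V$ shows that the second
summand is $\Gamma(C'',\sigma^*\T)$.  On $\Omega \cup A$ it gives
\[
\Gamma(C',\varphi^*\T) = \Gamma(\Omega,\varphi^*\T) + \Gamma(A,\varphi^*\T).
\]
Multiplying this equality by $h$, which is a unit on $A$, shows that the first
summand is $\Gamma(C',\varphi^*\T)$.  This proves the claim.

Now take $\eta_N = (\theta^N|_{C'}, \theta^{-N}|_{C''})$, which has norm
$p^{-N/2}$ by~\eqref{eq:theta}.  For large $N$, Lemma~\ref{lem:ift} gives
$w_N \in E$ with $\Psi(w_N,\eta_N)=0$ and $\|w_N\| \le c_2 p^{-N/2}$.  By the
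injectivity in Lemma~\ref{lem:spray}(\ref{s:coord}), the
sections~\eqref{eq:pieces} then agree on $C'$ and $C''$.  They glue to an
analytic section over $B^\an$, that is, to an algebraic section $s_N$.

On $\Omega$ we have $s_N = e_\Omega(hu_N)$, which gives~(\ref{g:jet}).  Line
bundles on $\Omega$ are trivial, and by Nakayama's lemma so are invertible
modules over $\O(\Omega)\{u\}$.  Hence $e_\Omega$ has homogeneous coordinates
which are convergent power series, and whose constant terms generate the unit
ideal of $\O(\Omega)$.  The largest absolute value of these constant terms is
bounded below on $\Omega$.  It follows that $\dist(s_N,\varphi) = O(\|u_N\|)$ on
$\Omega$, which gives~(\ref{g:dist}).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:glue}, part~(\ref{g:deg})]
By Nakayama's lemma, $e_\Omega^*H$ and $e_V^*H$ are isomorphic to the pull-backs
of $\varphi^*H$ and $\sigma^*H$.  Similarly, $G^*H$ is isomorphic to
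$\O_{\P^1}(\delta)$ on the projective line over $\O(A)\{t\}$, where the integer
$\delta$ depends only on the component of $A$.  Fix such isomorphisms.  After
shrinking $Y'$ and $Y''$, fix also trivialisations of $H$ on them.

Let $T_0,T_1$ be homogeneous coordinates on $\P^1$ with $\tau=T_1/T_0$.  Our
choices identify $s_N^*H$ with $\varphi^*H$ on $\Omega$ and with $\sigma^*H$ on
$V$.  On $A$ we trivialise it by $T_0^\delta$.  The transition isomorphism on
$C'$ is the value at $(w_N,\eta_N)$ of a fixed convergent power series with
invertible constant term.  It is therefore a fixed isomorphism multiplied by a
unit which tends to $1$ as $N \to \infty$.  The same holds on $C''$ if we use the
trivialisation $T_1^\delta = \theta^{N\delta}T_0^\delta$ instead.

So $s_N^*H$ is obtained from a fixed line bundle on $B$ by two operations.  The
first multiplies the transition functions by units $\upsilon$ with
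$\|\upsilon-1\|<1$.  This does not change the degree: the units
$1+y(\upsilon-1)$ define a family of line bundles parametrised by the connected
disc $|y| \le 1$.  The second multiplies the transition function on $C''$ by
$\theta^{\pm N\delta}$.  This twists the bundle by $\pm N$ times the divisor of
$\theta^\delta$ on $\Omega \cup A$.  Hence $\deg s_N^*H = O(N)$.
\end{proof}

\section{Approximation on compact sets}

In this section $L/k$ is a finite Galois extension, and $\Sigma$ is a non-empty
closed Galois-stable subset of $B(L)$.  We identify Galois orbits in $\Sigma$
with closed points of $B$.  The main example is $\Sigma=B(k)$.

We first record three consequences of Theorem~\ref{thm:kollar}, which go back
to~\cite{Kollar99,Kollar04}.

\begin{lemma} \label{lem:R}
\leavevmode
\begin{enumerate}
\item \label{r:unif} Let $k'/k$ be finite, and let $Z \subseteq B^\circ(k')$ be
compact.  There is $\epsilon>0$ such that, for all $b \in Z$, any two points of
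$\X_b(k')$ at distance at most $\epsilon$ are R-equivalent in $\X_b$.
\item \label{r:open} For each closed point $b \in B$, the R-equivalence classes
in $X(K_b)$ are open for the $b$-adic topology.
\item \label{r:lift} Let $b$ be a closed point of $B^\circ$.  If two points of
$X(K_b)$ have R-equivalent reductions in $\X_b(k(b))$, then they are
R-equivalent.
\end{enumerate}
\end{lemma}

\begin{proof}
Over each field concerned, the R-equivalent pairs form the image of $\ev$ on
rational points.  This image is open, because $\ev$ is smooth, and it contains
the diagonal.  That proves~(\ref{r:open}).  It also proves~(\ref{r:unif}), since
the part of the diagonal above $Z$ is compact.  For~(\ref{r:lift}), join the
reductions by a very free curve and apply Hensel's lemma to $\ev$.
\end{proof}

An analytic section defined near a closed point $b$ has a Taylor expansion there,
and so defines a point of $X(K_b)$.  We say that two sections \emph{agree to order
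$m$} at $b$ if they agree modulo the $m$th power of the maximal ideal.

\begin{theorem} \label{thm:main}
Let $S$ be a finite set of closed points in $\Sigma$, including all those whose
fibre is singular.  Let $\varphi$ be an analytic section of $f$ over an affinoid
containing $\Sigma$.  The following are equivalent.
\begin{enumerate}
\item \label{m:R} There is an algebraic section $\sigma$ such that, for every
$b \in \Sigma$, the points of $X(K_b)$ defined by $\varphi$ and $\sigma$ are
R-equivalent.
\item \label{m:app} There is an affinoid $\Omega \supseteq \Sigma$, contained in
the domain of $\varphi$, with the following property.  For all $m \ge 1$ and
$\epsilon>0$, some algebraic section $s$ agrees with $\varphi$ to order $m$ at
each point of $S$ and satisfies $\dist(s,\varphi) \le \epsilon$ on $\Omega$.
\end{enumerate}
When these hold, $\Omega$ may be chosen so that, for each fixed $m$, one can take
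$s$ of degree $O(\log(1/\epsilon))$ as $\epsilon \to 0$.
\end{theorem}

\begin{remark}
The affinoid $\Omega$ contains a disc about each point of $\Sigma$ and does not
depend on $\epsilon$.  By Cauchy's estimates, the convergence in~(\ref{m:app})
therefore implies convergence of all derivatives on $\Sigma$.
\end{remark}

We postpone the proof and give some consequences first.

\begin{corollary} \label{cor:cont}
Suppose that $f$ is smooth above every point of $B(k)$, and let
$\varphi \colon B(k) \to \X(k)$ be a continuous section.  Then $\varphi$ is a
uniform limit of algebraic sections if and only if there is an algebraic section
$\sigma$ such that $\varphi(b)$ and $\sigma(b)$ are R-equivalent in $\X_b(k)$ for
every $b \in B(k)$.  In particular, the closure of the set of algebraic sections
is open in the space of continuous sections.
\end{corollary}

\begin{proof}
We may assume that $B(k) \neq \emptyset$.  Let $\epsilon_0$ be given by
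Lemma~\ref{lem:R}(\ref{r:unif}) for $Z=B(k)$.  Two sections within $\epsilon_0$
of each other are R-equivalent at every point.  This shows that the condition is
necessary, and also that it is an open condition on $\varphi$.

Conversely, let $\sigma$ be as in the statement and let
$0<\epsilon \le \epsilon_0$.  For each $b \in B(k)$, the implicit function theorem
gives an analytic section through $\varphi(b)$ over a disc about $b$.  Shrink the
disc until this section is within $\epsilon$ of $\varphi$ at all its $k$-points.
A minimal finite subcover of $B(k)$ consists of disjoint discs.  We obtain an
analytic section $\psi$ over an affinoid containing $B(k)$, within $\epsilon$ of
$\varphi$ on $B(k)$.  For each $b \in B(k)$, the point $\psi(b)$ is R-equivalent
to $\varphi(b)$, and so to $\sigma(b)$.  By Lemma~\ref{lem:R}(\ref{r:lift}),
Theorem~\ref{thm:main} applies to $\psi$, with $\Sigma=B(k)$ and $S=\emptyset$.
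\end{proof}

\begin{corollary} \label{cor:const}
Let $Y$ be a smooth projective rationally connected variety over $k$, and let
$\varphi \colon B(k) \to Y(k)$ be a continuous map whose image lies in a single
R-equivalence class.  Then $\varphi$ is a uniform limit of morphisms $B \to Y$.
If $\varphi$ is locally analytic, then the morphisms can be chosen to converge
with all their derivatives, and to share finitely many prescribed jets with
$\varphi$.  When $B=\P^1$, no other continuous maps are limits of morphisms.
\end{corollary}

\begin{proof}
Apply Corollary~\ref{cor:cont} to $Y \times B \to B$, taking $\sigma$ constant.
A locally analytic map is analytic on a finite disjoint union of discs covering
$B(k)$.  So the second statement follows from Theorem~\ref{thm:main} and
Lemma~\ref{lem:R}(\ref{r:lift}).  For the last, a morphism $\P^1 \to Y$ sends
$\P^1(k)$ into one class, and we apply Corollary~\ref{cor:cont} again.
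\end{proof}

\begin{remark}
The first sentence of Corollary~\ref{cor:const} also has a short direct proof.
Replace $\varphi$ by a nearby locally constant map, pass a rational curve through
its values by Theorem~\ref{thm:kollar}, and approximate the resulting map
$B(k) \to \P^1(k)$ by a rational function.  That argument gives no control of
derivatives, and is confined to constant fibrations and a single class.
\end{remark}

\begin{corollary}
Let $Y$ be a smooth projective rationally connected variety over a number field
$F$.  For all but finitely many finite places $v$ of $F$, the conclusions of
Corollary~\ref{cor:const} hold for every curve $B$ over $F_v$ and every
continuous map $B(F_v) \to Y(F_v)$.
\end{corollary}

\begin{proof}
Koll\'ar and Szab\'o~\cite{KS} proved that R-equivalence over a local field is
trivial when the variety has good, separably rationally connected reduction and
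the residue field is large enough in terms of the dimension and degree.  These
conditions hold for all but finitely many $v$.
\end{proof}

Corollary~\ref{cor:cont} does not say which assignments of R-equivalence classes
to the points of $B(k)$ come from algebraic sections, and we do not determine
these in general.  The Brauer group shows that the condition cannot be omitted,
whatever the curve.

\begin{proposition} \label{prop:brauer}
Let $Y$ be a smooth projective variety over $k$, and let $\alpha \in \Br Y$.  If
$\varphi \colon B(k) \to Y(k)$ is a uniform limit of morphisms, then the function
$b \mapsto \inv \alpha(\varphi(b))$ is induced by a homomorphism
$\Pic B \to \Q/\Z$.  If $B(k) \neq \emptyset$ and the evaluation of $\alpha$ on
$Y(k)$ is not constant, then some continuous map $B(k) \to Y(k)$ is not a limit
of morphisms.
\end{proposition}

\begin{proof}
The evaluation of $\alpha$ is locally constant on the compact space $Y(k)$, so we
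may replace $\varphi$ by a nearby morphism $s$.  The function is then given by
pairing with $s^*\alpha$ under Lichtenbaum's pairing
$\Pic B \times \Br B \to \Q/\Z$~\cite{Lichtenbaum}.

Let $j \ge 1$ kill $\alpha$, and suppose that $B(k) \neq \emptyset$.  The
subgroup $j\Pic^0 B$ is open in the $p$-adic Lie group $\Pic^0 B$, so it contains
$[b-b']$ for some distinct $b,b' \in B(k)$.  A locally constant map sending $b$
and $b'$ to points with different invariants is then not a limit of morphisms.
\end{proof}

\begin{remark}
In positive genus a morphism can meet several classes.  Let $p \equiv 1 \pmod 3$,
let $Y$ be the cubic surface $x^3+y^3+z^3+pw^3=0$ over $\Q_p$, and let $B$ be its
plane section $w=0$.  Then $\Br Y/\Br \Q_p \cong (\Z/3\Z)^2$
by~\cite[Proposition~1]{CTKS}.  This group injects into $\Br B/\Br \Q_p$;
see~\cite{CTKS}, or~\cite[Theorem~3.2]{Bright} for more general surfaces reducing
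to a cone.  By Lichtenbaum's duality, $B(\Q_p)$ meets nine Brauer equivalence
classes of $Y(\Q_p)$, and so at least nine R-equivalence classes.
Corollary~\ref{cor:cont} applies to every continuous map which is pointwise
R-equivalent to the inclusion.  None of these maps is a limit of morphisms
factoring through $\P^1$.
\end{remark}

We turn to the proof of Theorem~\ref{thm:main}.  Distances between points of
$B(L)$ lie in a discrete set, and we place the annuli of Theorem~\ref{thm:glue}
in its gaps.

\begin{proof}[Proof that (\ref{m:R}) implies (\ref{m:app}), with the bound on the
degree]
Let $e$ be the ramification index of $L/\Q_p$, and put $\lambda=p^{-1/e}$.  Every
non-zero distance between points of $B(L)$ is an integral power of $\lambda$.

Let $b \in \Sigma$, with coordinate $z$ as in Section~\ref{sec:discs}, and let
\[
\Mer_b = \varinjlim_{r \to 0} \O(D(b,r))[1/z]
\]
be the field of meromorphic germs at $b$.  It is a henselian discretely valued
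field with completion $K_b$.  The pair $(\varphi,\sigma)$ is a $\Mer_b$-point of
$X \times X$.  The fibre of $\ev$ above it is smooth over $\Mer_b$, and has a
$K_b$-point by~(\ref{m:R}) and Theorem~\ref{thm:kollar}.  A smooth scheme over a
henselian discretely valued field has a rational point as soon as it has one over
the completion~\cite[\S 3.6]{BLR}.  So there is $g_b \in M(\Mer_b)$ with
$g_b(0)=\varphi$ and $g_b(\infty)=\sigma$.

Since $M$ is locally of finite presentation, $g_b$ and these equalities are
defined over $\O(D(b,r))[1/z]$ for small $r$.  Choose an integer $\nu_b$ so large
that this holds for $r=\lambda^{\nu_b-1}$, and that $\varphi$ is defined on that
disc.

The discs $D(b,\lambda^{\nu_b})$ cover the compact set $\Sigma$.  Choose a minimal
finite subcover, with centres $b_i$, coordinates $z_i$ and radii
$r_i=\lambda^{\nu_i}$.  These discs are disjoint.  Put
\[
r_i' = \lambda^{\nu_i-1/4}, \qquad r_i'' = \lambda^{\nu_i-3/4},
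\]
so that $r_i<r_i'<r_i''<r_i/\lambda$.  For $i \neq j$, the distance from a
conjugate of $b_i$ to a conjugate of $b_j$ is a power of $\lambda$ exceeding
$\max(r_i,r_j)$.  It therefore exceeds $\max(r_i'',r_j'')$, and the larger discs
$D(b_i,r_i'')$ are still disjoint.

Define $\Omega$, $A$ and $V$ from these radii as in the previous section.  Then
$\Sigma$ is contained in $\Omega$ and does not meet $A$.  The function given on
the $i$th disc by
\[
\theta = z_i^{2e} / p^{2\nu_i-1}
\]
satisfies~\eqref{eq:theta}.  Since $z_i$ is a unit on the $i$th annulus, the
$g_{b_i}$ together give an element $g \in M(A)$ joining $\varphi$ to $\sigma$.

Given $m$, let $h$ be a polynomial in $z_i$ on the $i$th disc which vanishes to
order $m$ at the points of $S$ in that disc, and nowhere else.  It has no zero on
$A$.  Theorem~\ref{thm:glue} now gives algebraic sections which agree with
$\varphi$ to order $m$ along $S$, lie within $c\,p^{-N/2}$ of $\varphi$ on
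$\Omega$, and have degree at most $cN$.  The affinoid $\Omega$ depends on neither
$m$ nor $N$.
\end{proof}

For the converse, we must bound from below the size of an R-equivalence class
near a singular fibre.

\begin{lemma} \label{lem:size}
Let $\varphi$ be an analytic section near a closed point $b$, with coordinate
$z$.  There are a disc $D$ about $b$ and an integer $m$ with the following
property.  For every closed point $a \in D \setminus \{b\}$, the fibre $\X_a$ is
smooth, and each $x \in \X_a(k(a))$ with $\dist(x,\varphi(a)) \le |z(a)|^m$ is
R-equivalent to $\varphi(a)$.
\end{lemma}

\begin{proof}
Choose a standard affine chart of the ambient projective space in which
$\varphi(b)$ has integral coordinates.  Take $D$ of radius less than $1$, and so
small that $D \setminus \{b\} \subset B^\circ$ and $\varphi$ has integral
coordinates on $D$.  Distances less than $1$ from $\varphi(a)$ are then computed
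by the maximum norm in this chart.

By Theorem~\ref{thm:kollar} and the descent from $K_b$ to $\Mer_b$ used above,
there is $g \in M(\Mer_b)$ with $g(0)=g(\infty)=\varphi$.  Let $M_\varphi$ be the
$\Mer_b$-scheme of very free curves sending $0$ to $\varphi$.  The morphism
$\ev_\infty \colon M_\varphi \to X_{\Mer_b}$ is smooth and sends the rational
point $g$ to $\varphi$.  So it has a section over a standard \'etale neighbourhood
of $\varphi$ with a rational point above $\varphi$.  Explicitly, there are
polynomials $P,Q \in \Mer_b[x,y]$, where $x$ denotes the affine coordinates and
$y$ is one more variable, and an element $y_0 \in \Mer_b$, such that
\[
P(\varphi,y_0)=0, \qquad \frac{\partial P}{\partial y}(\varphi,y_0) \neq 0,
\qquad Q(\varphi,y_0) \neq 0,
\]
and the projection to $X_{\Mer_b}$ from
\[
W = \{ (x,y) : x \in X_{\Mer_b},\ P(x,y)=0,\ Q(x,y) \neq 0 \}
\]
factors through $\ev_\infty$.

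After shrinking $D$, all this is defined over $\O(D)[1/z]$.  A non-zero
meromorphic germ has absolute value equal to a constant times a power of $|z|$ on
a small punctured disc.  So, shrinking $D$ again, there is $j$ such that the
following holds for all $a \in D \setminus \{b\}$, where $\zeta=|z(a)|<1$.  The
values at $a$ of $y_0$ and of the coefficients of $P$ and $Q$ have absolute value
at most $\zeta^{-j}$.  The values of $\partial P/\partial y$ and $Q$ at
$(\varphi(a),y_0(a))$ have absolute value at least $\zeta^j$.

Let $x \in \X_a(k(a))$ be within $\zeta^m$ of $\varphi(a)$, and expand
$P(x,y_0(a)+\xi)=\sum_i P_i \xi^i$.  There is $j'$, depending only on $j$ and the
degree of $P$, such that $|P_i| \le \zeta^{-j'}$ for all $i$ and
$|P_0| \le \zeta^{m-j'}$.  For $m$ large, independently of $a$, we also have
$|P_1| \ge \zeta^j$.  Hensel's lemma then gives a root $\xi \in k(a)$ with
$|\xi| \le \zeta^{m-j-j'}$, provided again that $m$ is large.  Increasing $m$ once
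more ensures that $Q(x,y_0(a)+\xi) \neq 0$.  Thus $x$ lifts to a $k(a)$-point of
the fibre of $W$ at $a$, and this gives a rational curve joining $\varphi(a)$ to
$x$.
\end{proof}

\begin{proof}[Proof that (\ref{m:app}) implies (\ref{m:R})]
For each $b \in S$, choose a disc $D_b=D(b,r_b) \subseteq \Omega$ as in
Lemma~\ref{lem:size}.  Take $m$ large enough for that lemma at every point of
$S$.  By Lemma~\ref{lem:R}(\ref{r:open}), we may also assume that a section
agreeing with $\varphi$ to order $m$ at $b \in S$ is R-equivalent to $\varphi$ in
$X(K_b)$.

For each of the finitely many fields $k'$ between $k$ and $L$, the points of
$\Sigma \cap B(k')$ outside the discs $D_b$ form a compact subset of
$B^\circ(k')$.  Choose $\epsilon<1$ small enough for
Lemma~\ref{lem:R}(\ref{r:unif}) on all these sets, and such that
$\epsilon \le r_b^m$ for all $b \in S$.  Let $\sigma$ be the section given
by~(\ref{m:app}) for this $m$ and $\epsilon$.

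At the points of $S$, condition~(\ref{m:R}) holds by the choice of $m$.  On $D_b$,
the affine coordinates of $\sigma$ and $\varphi$ differ by functions of norm at
most $\epsilon$ which are divisible by $z^m$.  The maximum principle gives
\[
\dist(\sigma(a),\varphi(a)) \le \epsilon\,(|z(a)|/r_b)^m \le |z(a)|^m
\qquad (a \in D_b).
\]
So $\sigma(a)$ and $\varphi(a)$ are R-equivalent in $\X_a(k(a))$ for every
$a \in \Sigma \setminus S$.  This follows from Lemma~\ref{lem:size} if $a$ lies in
some $D_b$, and from the choice of $\epsilon$ otherwise.  By
Lemma~\ref{lem:R}(\ref{r:lift}), $\sigma$ and $\varphi$ are then R-equivalent in
$X(K_a)$.  This finishes the proof of Theorem~\ref{thm:main}.
\end{proof}

\end{document}
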